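\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\bT}{\mathbf T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fl}{\operatorname{fl}}

\title[Endpoint jump and variation bounds]{Endpoint jump and variation bounds for Walsh and Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For both Walsh and trigonometric series, we show that the $r$-jump inequality for partial sums holds in $L^p(w)$ for all $w\in A_q$ if and only if $r\ge2$ and $p\ge qr'$. This includes the endpoint $r=2$ of the variation norm Carleson theorem. For $r>2$ we prove that the $r$-variation is of weak type $(r',r')$, also with $A_1$ weights, and admits a pointwise sparse bound with $L^{r'}$ averages. This settles the endpoint left open by Di Plinio--Do--Uraltsev. We also show that at $r=2$ the supremum over jump heights cannot be taken inside the norm. The proof uses a one-sided selection of trees and needs neither density nor L\'epingle's inequality.
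\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Let $(e_n)$ be either the Walsh--Paley system $(W_n)_{n\ge0}$ or the trigonometric system $(e^{2\pi inx})_{n\in\ZZ}$ on $\TT=[0,1)$. All our results hold for both. For $f\in L^1(\TT)$ and integers $a<b$, with $a\ge0$ in the Walsh case, put
$$S_{a,b}f=\sum_{a\le n<b}\widehat f(n)e_n,\qquad \widehat f(n)=\langle f,e_n\rangle .$$
The theorem of Carleson and Hunt \cite{Ca,Hu}, and its Walsh analogue due to Billard and Sj\"olin \cite{Bi,Sj}, bound $\sup_{a,b}|S_{a,b}f|$ in $L^p$ for $1<p<\infty$. Finer information on convergence is carried by the variation and the jump counting function,
$$V^rf=\sup\Big(\sum_j|S_{a_j,b_j}f|^r\Big)^{1/r},\qquad N_\lambda f=\sup\#\{j:|S_{a_j,b_j}f|>\lambda\}.$$
Both suprema are taken pointwise, over finite families of disjoint intervals $[a_j,b_j)$. Note that $\lambda(N_\lambda f)^{1/r}\le V^rf$.

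The maximal function $M$ and the Muckenhoupt classes $A_q$ are defined with dyadic intervals in the Walsh case, and with all arcs in the trigonometric case. We write $M_tw=(M(w^t))^{1/t}$ and $r'=r/(r-1)$. For a dyadic interval $I$, let $I^*=I$ in the Walsh case, and let $I^*=3I\subset\TT$ in the trigonometric case. Our main results are as follows.

\begin{theorem}\label{t.jump}
Let $1<p,r<\infty$ and $1\le q<\infty$. The inequality
\begin{equation}\label{e.jump}
\sup_{\lambda>0}\big\|\lambda(N_\lambda f)^{1/r}\big\|_{L^p(w)}\le C_{p,r,w}\|f\|_{L^p(w)}
\end{equation}
holds for every $w\in A_q$ if and only if $r\ge2$ and $p\ge qr'$.
\end{theorem}

\begin{theorem}\label{t.var}
Let $2<r<\infty$.
\begin{enumerate}
\item[(a)] If $w\in A_1$, then $\|V^rf\|_{L^{r',\infty}(w)}\le C_{r,w}\|f\|_{L^{r'}(w)}$.
\item[(b)] If $r'<p<\infty$ and $w\in A_{p/r'}$, then $\|V^rf\|_{L^p(w)}\le C_{p,r,w}\|f\|_{L^p(w)}$.
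\item[(c)] For each $f\in L^{r'}$ there is a family $\mathcal S$ of dyadic intervals $I$, containing pairwise disjoint subsets of measure at least $|I|/2$, such that almost everywhere
$$V^rf\le C_r\sum_{I\in\mathcal S}\Big(\frac1{|I^*|}\int_{I^*}|f|^{r'}\Big)^{1/r'}1_I .$$
\end{enumerate}
\end{theorem}

At $r=2$ one might hope to move the supremum in \eqref{e.jump} inside the norm. This is impossible.

\begin{theorem}\label{t.counter}
For every $A>0$ there is $f$ with $|f|=1$ such that $\sup_{\lambda>0}\lambda(N_\lambda f)^{1/2}>A$ on a set of measure greater than $1/2$.
\end{theorem}

The positive assertions above all come from a single inequality.

\begin{theorem}\label{t.main}
Let $t>1$ and $s\ge0$. For every integrable $w\ge0$, every $\lambda>0$ and every $0<\delta\le\infty$,
\begin{equation}\label{e.main}
\int_{\{Mf\le\delta\}}N_\lambda f\;w\le C_{s,t}\,\lambda^{-2}\min(1,\delta/\lambda)^s\int|f|^2M_tw .
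\end{equation}
\end{theorem}

For example, if $w\in A_1$ then $M_tw\le Cw$ for some $t>1$, by the reverse H\"older inequality. So \eqref{e.main} with $\delta=\infty$ is the case $p=r=2$ of Theorem~\ref{t.jump}. The other deductions are in Section~\ref{s.theorems}.

Weighted bounds for the Carleson operator go back to Hunt and Young \cite{HY}. Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW} proved the unweighted trigonometric case of Theorem~\ref{t.var}(b), and a \emph{restricted} weak type estimate at $p=r'$. Do and Lacey \cite{DLW} bounded the Walsh variation on $L^p(w)$ for $w\in A_q$, under the conditions $r>2q$ and $1/r<1/q-1/p$; see \cite{DLF} for Fourier series. For Fourier integrals, Di Plinio, Do and Uraltsev \cite{DDU} proved a bilinear sparse bound with $L^\rho$ averages for each $\rho>r'$, and deduced (b). Thus (b) is not new in the trigonometric setting. Vector-valued extensions, also away from the endpoints, are in \cite{CJOW,DLV}.

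The weak type $(r',r')$ estimate is recorded as unknown in \cite{DDU}. To our knowledge, parts (a) and (c) of Theorem~\ref{t.var}, and the cases $r=2$ and $p=r'$ of Theorem~\ref{t.jump}, are new in both systems, even for $w\equiv1$. The unweighted inequalities pass to the real line (Remark~\ref{r.line}).

For martingales and singular integrals, a jump inequality with exponent $2$ is the accepted endpoint of L\'epingle's inequality; see \cite{Lep,PX,Bo,JSW}. Theorem~\ref{t.jump} supplies this endpoint for Carleson's theorem. It also gives, for disjoint intervals and $w\in A_1$,
$$\sup_{\lambda>0}\lambda^2\sum_jw(\{|S_{a_j,b_j}f|>\lambda\})\le C_w\|f\|_{L^2(w)}^2 .$$
The corresponding strong estimate, conjectured by Rubio de Francia \cite{RdF}, was recently shown to fail on the line \cite{SS,Kr}.

The proof has two main steps. The first treats Lebesgue measure. We use the notion of size, and the orthogonality argument for trees, of Lacey and Thiele \cite{LT}. We combine them with the pointwise approach to Carleson's theorem described by Demeter \cite[Section 4]{De}, who traces it to \cite{Ca,MTT,DLTT}: at a given point and frequency, each level of size involves only one tree. The new feature is that a selected tree removes only tiles at or above its own frequency. As a result, every jump over an interval $[a,b)$ can be charged to a tree whose frequency lies in $[a,b]$. No tree is charged more than twice, so no variational estimate on a single tree is needed.

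The second step introduces the weight. It rests on the fact that convex variation functionals of $f$ are essentially constant on intervals away from the support of $f$ (Lemma~\ref{l.offsupport}). The same fact makes the sparse domination method of Lerner \cite{Ler} and Lerner--Ombrosi \cite{LO} applicable.

\section{Walsh and Fourier packets}\label{s.packets}

We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on the exponents. Fix $f\in L^2$. Let $I\subset\TT$ be dyadic with $|I|=2^{-k}$, and let $\xi$ be an integer, nonnegative in the Walsh case. To the pair $(I,\xi)$ we attach an interval $\omega(I,\xi)$ with right endpoint $\xi$, a set $\Phi(I,\xi)$ of packets, and a function $F_I^\xi$ supported in $I$. In both systems we put
$$\alpha(I,\xi)=\max_{\phi\in\Phi(I,\xi)}\frac{|\langle f,\phi\rangle|}{|I|}.$$

\subsection{The Walsh case}
Recall that $W_n$ is the product of the functions $W_{2^j}$ over the nonzero binary digits of $n$. On $I$, the function $W_n$ is constant if $n<2^k$, and $W_{2^k}=|I|^{1/2}h_I$, where $h_I$ is the Haar function. If $2^k$ divides $u$, then
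\begin{equation}\label{e.walshproj}
1_IS_{u,u+2^k}f=|I|^{-1}\langle f,1_IW_u\rangle1_IW_u .
\end{equation}
Two such packets $1_IW_u$ are orthogonal if their tiles $I\times[u,u+2^k)$ are disjoint.

Let $u$ be the largest multiple of $2^{k+1}$ with $u\le\xi$, and put $\omega(I,\xi)=[u,\xi]$. If $\xi<u+2^k$, put $\Phi(I,\xi)=\{0\}$ and $F_I^\xi=0$. Otherwise put
$$\Phi(I,\xi)=\{c1_IW_u:|c|\le1\},\qquad F_I^\xi=1_IS_{u,u+2^k}f .$$
In the latter case $1_IW_u=\pm|I|^{1/2}h_IW_\xi$, so
\begin{equation}\label{e.haar}
W_\xi F_I^\xi=\langle fW_\xi,h_I\rangle h_I,\qquad\alpha(I,\xi)^2|I|=|\langle fW_\xi,h_I\rangle|^2 .
\end{equation}

\subsection{The trigonometric case}
Let $d$ be the distance on the circle, and let $\chi_I(x)=(1+d(x,I)/|I|)^{-4}$. Put
$$\omega(I,\xi)=[\xi-4\cdot2^k,\xi],\qquad B_k(\xi)=[\xi-4\cdot2^k,\xi-2^k/4].$$
Let $\Phi(I,\xi)$ consist of the trigonometric polynomials $\phi$ with spectrum in $B_k(\xi)$ and $|\phi|\le\chi_I$.

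Write $T_\mu f=\sum_n\mu(n)\widehat f(n)e_n=f*\check\mu$. Suppose that $\mu$ is smooth, is supported in an interval of length $O(2^k)$, and satisfies $|\mu^{(j)}|\le A2^{-jk}$ for $0\le j\le10$. Poisson summation gives
\begin{equation}\label{e.kernel}
|\check\mu(y)|\lesssim A2^k(1+2^kd(y,0))^{-10}.
\end{equation}
In particular $|\check\mu(x-y)|\lesssim A2^k\chi_I(y)/\chi_I(x)$. Hence, if $\mu$ is supported in $B_k(\xi)$,
\begin{equation}\label{e.bump}
|T_\mu f(x)|\lesssim A\,\alpha(I,\xi)/\chi_I(x),\qquad x\in\TT .
\end{equation}
Fix a smooth $\theta$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. The function $\psi(v)=\theta(v/2)-\theta(v)$ is supported in $[1/2,2]$. Put
$$F_I^\xi=1_I\sum_n\psi(2^{-k}(\xi-n))\widehat f(n)e_n .$$

\begin{lemma}\label{l.basic}
In both systems the following hold.
\begin{enumerate}
\item[(i)] $|F_I^\xi|\lesssim\alpha(I,\xi)\lesssim\inf_IMf$.
\item[(ii)] If $I\subset J$, then $\omega(J,\xi)\subset\omega(I,\xi)$.
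\item[(iii)] If $I\subsetneq J$ and $\eta\in\omega(J,\xi)$, then $\omega(J,\eta)\subset\omega(I,\xi)$ and
$$|F_I^\xi-F_I^\eta|\lesssim\frac{|I|}{|J|}\alpha(I,\xi).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{e.walshproj} and \eqref{e.bump}. The inclusions are immediate from the definitions. In the Walsh case of (iii), the digits of $\xi$ and $\eta$ agree from position $k$ on, so $F_I^\xi=F_I^\eta$. In the trigonometric case, $0\le\xi-\eta\le4/|J|\le2\cdot2^k$. So $\psi(2^{-k}(\xi-\cdot))-\psi(2^{-k}(\eta-\cdot))$ is supported in $B_k(\xi)$, and \eqref{e.bump} applies with $A\lesssim|I|/|J|$.
\end{proof}

\section{Discretization}\label{s.discrete}

The core of the paper is the unweighted case of Theorem~\ref{t.main}.

\begin{proposition}\label{p.lebesgue}
Let $s\ge0$, $\lambda>0$, $0<\delta\le\infty$ and $E_\delta=\{Mf\le\delta\}$. Then
\begin{equation}\label{e.lebesgue}
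\int_{E_\delta}N_\lambda f\le C_s\lambda^{-2}\min(1,\delta/\lambda)^s\|f\|_2^2 .
\end{equation}
\end{proposition}

We may assume that $E_\delta\ne\emptyset$. By monotone convergence, and a modulation of $f$ in the trigonometric case, it suffices to consider intervals $[a,b)\subset[0,2^K)$, with bounds independent of $K$. Define
$$R_{a,b}f(x)=\max\Big(\alpha(I_0,\xi)+\Big|\sum_{I\supset I_0}F_I^\xi(x)\Big|\Big).$$
The maximum is over all pairs with $x\in I_0$, $|I_0|\ge2^{-K}$ and $\omega(I_0,\xi)\subset[a,b]$, and it is zero if there are none.

Let $\tilde f=e_{2^K-1}\bar f$. For $0\le n<2^K$, the coefficient of $\tilde f$ at $2^K-1-n$ is $\overline{\widehat f(n)}$. So passing to $\tilde f$ reflects the frequencies and preserves $|f|$.

\begin{lemma}\label{l.discrete}
For $0\le a<b\le2^K$,
$$|S_{a,b}f|\lesssim R_{a,b}f+R_{2^K-b,2^K-a}\tilde f+\max_{a\le n<b}|\widehat f(n)| .$$
\end{lemma}

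\begin{proof}
\emph{Walsh case.} Let $c$ be the integer in $[a,b]$ divisible by the highest power of two, where $0$ is divisible by all powers. If $c\ne0$, then $b-c$ and $c-a$ are smaller than that power. Suppose that $2^\kappa\le b-c<2^{\kappa+1}$, and let $I_0\ni x$ have length $2^{-\kappa}$. Then $\omega(I_0,b)=[c,b]$, and the binary expansion of $b-c$ gives $S_{c,b}f(x)=\sum_{I\supset I_0}F_I^b(x)$. After reflection, the same argument applies to $S_{a,c}f$.

\emph{Trigonometric case.} If $b-a<4$, the last term suffices. Otherwise choose $\kappa\ge0$ with $4\cdot2^\kappa\le b-a<8\cdot2^\kappa$, and let $I_0\ni x$ have length $2^{-\kappa}$. Put
$$\theta_+(n)=\theta\Big(\frac{b-n}{2^{\kappa+1}}\Big),\qquad\theta_-(n)=\theta\Big(\frac{n-a+1}{2^{\kappa+1}}\Big).$$
On the integers,
$$1_{[a,b)}=1_{(-\infty,b)}\theta_++1_{[a,\infty)}\theta_-+(1-\theta_+)(1-\theta_-).$$
The first term equals $\sum_{k=0}^\kappa\psi(2^{-k}(b-n))$, so it contributes $\sum_{I\supset I_0}F_I^b(x)$. The second term becomes one of the same kind after reflection.

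The third term is smooth at scale $2^\kappa$ and is supported in $[a,b-2^\kappa]$. This interval is covered by the three sets $B_\kappa(\xi)$ with $\xi=a+4\cdot2^\kappa$, $\min(b,a+6\cdot2^\kappa)$ and $b$. Consecutive sets overlap in length at least $2^\kappa$, and $\omega(I_0,\xi)\subset[a,b]$ for each of the three values. A partition of unity and \eqref{e.bump} bound the contribution by $CR_{a,b}f(x)$.
\end{proof}

The number of $n$ with $|\widehat f(n)|>\lambda$ is at most $\lambda^{-2}\|f\|_2^2$. It is zero if $\lambda\ge\delta$, because $\|f\|_1\le\delta$. Hence it suffices to prove \eqref{e.lebesgue} with $N_\lambda f$ replaced by
$$\cN_\lambda(x)=\sup\#\{j:R_{a_j,b_j}f(x)>\lambda\},$$
the supremum being over disjoint intervals $[a_j,b_j)\subset[0,2^K)$. This is done in Section~\ref{s.proof}.

\section{Decomposition of the phase plane}\label{s.decomp}

Let $\cD$ be the finite set of dyadic intervals that meet $E_\delta$ and have length at least $2^{-K}$. Every dyadic ancestor of a member of $\cD$ is in $\cD$.

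\subsection{Size bounds}
The following is a version of the standard estimate of size by the maximal function.

\begin{lemma}\label{l.size}
There is an absolute constant $C_0$ such that, for all $\xi$ and all dyadic $J$,
$$\sum_{I\in\cD,\ I\subset J}\alpha(I,\xi)^2|I|\le C_0^2\delta^2|J| .$$
\end{lemma}

\begin{proof}
We may assume that $\delta<\infty$ and $J\in\cD$.

\emph{Walsh case.} Replace $fW_\xi$ by its average on each maximal dyadic interval that misses $E_\delta$. The resulting function is bounded by $2\delta$ and has the same Haar coefficients on $\cD$. Now use \eqref{e.haar} and Bessel's inequality on $J$.

\emph{Trigonometric case.} By modulation take $\xi=0$. Write $\alpha_I(h)$ for the coefficient $\alpha(I,0)$ of a function $h$. For $I\subset J$ we have $\alpha_I(f1_{\TT\setminus3J})\lesssim\delta(|I|/|J|)^3$, which gives an acceptable contribution. So we may replace $f$ by $f1_{3J}$, keeping $E_\delta$ and $\cD$ unchanged. Then $\|f\|_1\le3\delta|J|$, and it suffices to bound the sum over all of $\cD$ by $C\delta\|f\|_1$.

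Let $f=g+b$, with $b=\sum_Lb_L$, be the dyadic Calder\'on--Zygmund decomposition at height $3\delta$. Thus $|g|\le6\delta$, $\|g\|_1\le\|f\|_1$ and $\sum_L\|b_L\|_1\le2\|f\|_1$, and each $3L$ misses $E_\delta$. Packets $\phi_I\in\Phi(I,0)$ are orthogonal when their scales differ by a factor greater than $16$. By Schur's test,
$$\sum_I\alpha_I(g)^2|I|\lesssim\|g\|_2^2\lesssim\delta\|f\|_1 .$$

Reproducing $\phi\in\Phi(I,0)$ by a smooth multiplier and using \eqref{e.kernel}, we get $|\phi'|\lesssim\chi_I/|I|$. Since $b_L$ has mean zero,
$$\alpha_I(b_L)|I|\lesssim\|b_L\|_1\min(1,|L|/|I|)\sup_L\chi_I .$$
If $I\in\cD$ and $|I|<|L|$, then $I$ is disjoint from $3L$. So the sum of these terms over the $I\in\cD$ of a fixed length $\ell$ is at most $C\|b_L\|_1\min(|L|/\ell,(\ell/|L|)^3)$. It follows that $\sum_{I\in\cD}\alpha_I(b)|I|\lesssim\|f\|_1$. Finally, $\alpha_I(b)\le\alpha_I(f)+\alpha_I(g)\lesssim\delta$ for $I\in\cD$, by Lemma~\ref{l.basic}(i).
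\end{proof}

\subsection{One-sided tree selection}

\begin{definition}
A \emph{top} is a pair $(J,\eta)$, where $J\in\cD$ and $\eta\in[0,2^K]$ is an integer. Given a set $\bT$ of tops, an interval $I\in\cD$ is \emph{free at $\xi$} if there is no $(J,\eta)\in\bT$ with $I\subset J$ and $\eta\in\omega(I,\xi)$.
\end{definition}

By Lemma~\ref{l.basic}(ii), the ancestors of an interval free at $\xi$ are free at $\xi$. A top $(J,\eta)$ has no effect at frequencies $\xi<\eta$.

\begin{lemma}\label{l.select}
For every $\sigma>0$ there is a set $\bT$ of tops with
\begin{equation}\label{e.count}
\sum_{(J,\eta)\in\bT}|J|\lesssim\sigma^{-2}\|f\|_2^2
\end{equation}
such that, for all $0\le\xi\le2^K$ and all dyadic $J$,
\begin{equation}\label{e.small}
\sum_{I\subset J,\ I\text{ free at }\xi}\alpha(I,\xi)^2|I|\le\sigma^2|J| .
\end{equation}
If $\sigma\ge C_0\delta$, one may take $\bT=\emptyset$.
\end{lemma}

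\begin{proof}
The last assertion is Lemma~\ref{l.size}. In general, put $\gamma(I,\xi)=\min(2,\alpha(I,\xi)/\sigma)$ and start with $\bT=\emptyset$. Treat $\xi=0,1,\dots,2^K$ in increasing order. As long as some $J\in\cD$ satisfies
\begin{equation}\label{e.large}
\sum_{I\subset J,\ I\text{ currently free at }\xi}\gamma(I,\xi)^2|I|>|J|,
\end{equation}
add $(J,\xi)$ to $\bT$. The pairs $(I,\xi)$ in this sum are called \emph{selected}, and they form the tree with top $(J,\xi)$. After this step no subinterval of $J$ is free at $\xi$. So the process terminates, and no pair is selected twice.

At the end, \eqref{e.large} fails for all $J$ and $\xi$. Taking $J=I$ shows that $\gamma(I,\xi)\le1$ when $I$ is free at $\xi$. For such $I$ we therefore have $\gamma=\alpha/\sigma$, and \eqref{e.small} follows.

The order of selection has the following consequence. If $(J,\xi)\in\bT$ and $(I',\xi')$ is selected, then
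\begin{equation}\label{e.sep}
\xi<\xi'\ \text{ and }\ \xi\in\omega(I',\xi')\quad\Longrightarrow\quad I'\not\subset J .
\end{equation}
For each selected $P=(I,\xi)$, write $\gamma_P=\gamma(I,\xi)$ and choose $\phi_P\in\Phi(I,\xi)$ with $\langle f,\phi_P\rangle=\alpha(I,\xi)|I|$. Put
$$G=\sum_P\gamma_P\phi_P,\qquad\Gamma=\sum_P\gamma_P^2|I| .$$
Then $\sum_{\bT}|J|\le\Gamma$ by \eqref{e.large}, and $\sigma\Gamma\le\langle f,G\rangle$. So \eqref{e.count} follows once we show that $\|G\|_2^2\lesssim\Gamma$. Below, $P'=(I',\xi')$ is another selected pair, $|I|=2^{-k}$ and $|I'|=2^{-k'}$.

\emph{Walsh case.} We claim that the $\phi_P$ are orthogonal. Otherwise the tiles $I\times[u,u+2^k)$ and $I'\times[u',u'+2^{k'})$ of two nonzero packets meet, and we may assume that $I'\subset I$. If $I'=I$, then $u'=u$ and we may assume that $\xi<\xi'$. If $I'\subsetneq I$, then $\xi\in[u,u+2^{k+1})\subset[u',u'+2^{k'})$, whereas $\xi'\ge u'+2^{k'}$. In both cases $u'\le\xi<\xi'$. This contradicts \eqref{e.sep} for the top of the tree containing $P$.

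\emph{Trigonometric case.} Call $P$ and $P'$ \emph{linked} if $B_k(\xi)$ meets $B_{k'}(\xi')$. Other pairs give orthogonal packets. By \eqref{e.sep}, the selected frequencies for a fixed $I'$ are more than $4\cdot2^{k'}$ apart. So if $|k-k'|\le4$, each $I'$ occurs in boundedly many pairs linked to $P$. By Schur's test, the terms of $\|G\|_2^2$ with $|k-k'|\le4$ sum to $O(\Gamma)$.

Now fix $P$ in the tree with top $(J,\xi)$, and consider the linked $P'$ with $k'\ge k+5$. They satisfy
$$0<2^{k'}/4-4\cdot2^k\le\xi'-\xi\le4\cdot2^{k'} .$$
Thus $I'$ determines $\xi'$, and $I'\cap J=\emptyset$ by \eqref{e.sep}. Let $P'$ and $P''$ be two such pairs with $k''\ge k'+5$. The displayed inequalities give $0<\xi''-\xi'\le4\cdot2^{k''}$, so $I''\cap I'=\emptyset$, again by \eqref{e.sep}. Hence each point lies in at most five of the intervals $I'$. Since $\gamma\le2$,
$$\sum_{P'}\gamma_P\gamma_{P'}|\langle\phi_P,\phi_{P'}\rangle|\lesssim\sum_{P'}\int\chi_I\chi_{I'}\lesssim\sum_{P'}\int_{I'}\chi_I\lesssim\int_{\TT\setminus J}\chi_I .$$
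The sum of the last integral over the $I\subset J$ of length $2^{-k}$ is $O(2^{-k})$. So each tree contributes $O(|J|)$, and all the trees together contribute $O(\Gamma)$.
\end{proof}

\section{The tree estimate}\label{s.tree}

Only a maximal estimate is needed on a single tree.

\begin{lemma}\label{l.tree}
Let $\cF$ be a finite family of dyadic subintervals of a dyadic interval $J$, closed under passing to ancestors contained in $J$. Suppose that
$$\sum_{I\in\cF,\ I\subset J'}\alpha(I,\eta)^2|I|\le\sigma^2|J'|$$
for all dyadic $J'$. Put
$$g_k=\sum_{I\in\cF,\ |I|=2^{-k}}F_I^\eta,\qquad H=\sup_{k_1\le k_2}\Big|\sum_{k=k_1}^{k_2}g_k\Big| .$$
Then $\|H\|_s\le C_s\sigma|J|^{1/s}$ for $2\le s<\infty$.
\end{lemma}

\begin{proof}
We may assume that $J\in\cF$. By Lemma~\ref{l.basic}(i) and the John--Nirenberg inequality for Carleson sequences,
\begin{equation}\label{e.square}
\Big\|\Big(\sum_k|g_k|^2\Big)^{1/2}\Big\|_s\lesssim\Big\|\sum_{I\in\cF}\alpha(I,\eta)^21_I\Big\|_{s/2}^{1/2}\lesssim\sigma|J|^{1/s}.
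\end{equation}
In the Walsh case the functions $W_\eta g_k$ are martingale differences by \eqref{e.haar}. The inequalities of Doob and Burkholder then finish the proof.

In the trigonometric case, modulate so that $\eta=0$. Let $\Omega_k$ be the union of the $I\in\cF$ of length $2^{-k}$. Then $g_k=1_{\Omega_k}u_k$, where $u_k=\sum_n\psi(-2^{-k}n)\widehat f(n)e_n$. Let $\Delta_k$ have the multiplier $\tilde\psi(-2^{-k}n)$, where $\tilde\psi$ is smooth, equals $1$ on $[1/2,2]$ and is supported in $[1/4,4]$. Thus $\Delta_ku_k=u_k$.

First replace each $g_k$ by $\Delta_kg_k$. If $k$ is restricted to one residue class modulo $5$, the partial sums of $\sum_k\Delta_kg_k$ are obtained from the full sum by smooth low-pass multipliers. So they are dominated by its maximal function. The maximal theorem, the Littlewood--Paley inequality
$$\Big\|\sum_k\Delta_kg_k\Big\|_s\lesssim\Big\|\Big(\sum_k|g_k|^2\Big)^{1/2}\Big\|_s,$$
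and \eqref{e.square} give the required bound.

It remains to estimate the sum of the errors
$$g_k-\Delta_kg_k=1_{\Omega_k}\Delta_k(1_{\TT\setminus\Omega_k}u_k)-1_{\TT\setminus\Omega_k}\Delta_k(1_{\Omega_k}u_k).$$
Since $\alpha(I,0)\le\sigma$ on $\cF$, \eqref{e.bump} gives $|u_k(y)|\lesssim\sigma(1+2^kd(y,\Omega_k))^4$. With \eqref{e.kernel}, this yields
$$|g_k-\Delta_kg_k|(x)\lesssim\sigma\sum_{z\in\partial\Omega_k}(1+2^kd(x,z))^{-5}.$$
Let $\cL$ consist of $J$ and the maximal dyadic subintervals of $J$ that are not in $\cF$. Then $\sum_{L\in\cL}1_L\le2\cdot1_J$. Every $z\in\partial\Omega_k$ is an endpoint of some $L\in\cL$ with $|L|\ge2^{-k}$. For such $L$ and $z$, and for $h\ge0$,
$$\int h(x)(1+2^kd(x,z))^{-5}\,dx\lesssim\int_{L_{z,k}}Mh .$$
Here $L_{z,k}$ is the part of $L$ whose distance from $z$, measured within $L$, lies in $(2^{-k-1},2^{-k}]$. For fixed $L$ and $z$ these sets are disjoint. Therefore
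$$\int h\sum_k|g_k-\Delta_kg_k|\lesssim\sigma\sum_{L\in\cL}\int_LMh\lesssim\sigma|J|^{1/s}\|h\|_{s'} ,$$
and duality completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{p.lebesgue}}\label{s.proof}

Let $\sigma_0=\min(c\lambda,C_0\delta)$, where $c>0$ is a small absolute constant, and let $\sigma_n=2^{-n}\sigma_0$. Apply Lemma~\ref{l.select} separately for each $\sigma_n$. Call the resulting set of tops $\bT_n$, and let $\cF_n(\xi)$ be the family of intervals free at $\xi$ with respect to $\bT_n$. Tops of different levels are regarded as distinct.

To each top $\tau=(J,\eta)$ we attach a set $U_\tau$. If $\tau\in\bT_0$, put $U_\tau=J$. If $\tau\in\bT_{n+1}$ with $n\ge0$, let $H_\tau$ be the function of Lemma~\ref{l.tree} for the family $\{I\in\cF_n(\eta):I\subset J\}$, and put
$$U_\tau=\{H_\tau>2^{-n/2}\lambda/8\}.$$
By \eqref{e.small}, Lemma~\ref{l.tree} applies with $\sigma=\sigma_n$.

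\begin{lemma}\label{l.charge}
If $x\in E_\delta$ and $R_{a,b}f(x)>\lambda$, then there is a top $\tau=(J,\eta)$, of some level, with $\eta\in[a,b]$ and $x\in U_\tau$.
\end{lemma}

\begin{proof}
Suppose that there is no such top, and let $(I_0,\xi)$ attain the maximum in $R_{a,b}f(x)$. Every $I\supset I_0$ lies in $\cD$ and satisfies $\omega(I,\xi)\subset[a,b]$. So, by our supposition, it lies in $\cF_0(\xi)$. In particular $\alpha(I_0,\xi)\le\sigma_0$.

For $I\supset I_0$, let $n(I)$ be the supremum of the $n$ with $I\in\cF_0(\xi)\cap\dots\cap\cF_n(\xi)$. Then $\alpha(I,\xi)\le\sigma_{n(I)}$, and $F_I^\xi=0$ if $n(I)=\infty$. The function $n(I)$ is nondecreasing in $I$. So, for each finite value $n$ that it takes, the intervals with $n(I)=n$ form a chain $I'\subset I\subset I''$. Since $I''\notin\cF_{n+1}(\xi)$, there is $\tau=(J,\eta)\in\bT_{n+1}$ with
$$I''\subset J,\qquad\eta\in\omega(I'',\xi)\subset[a,b].$$

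We claim that every $I$ with $I'\subsetneq I\subsetneq I''$ lies in $\cF_n(\eta)$. Otherwise there is $(J',\eta')\in\bT_n$ with $I\subset J'$ and $\eta'\in\omega(I,\eta)$. Since $\eta\in\omega(I,\xi)$, Lemma~\ref{l.basic}(iii) gives $\eta'\in\omega(I',\xi)$. This contradicts $I'\in\cF_n(\xi)$.

Use Lemma~\ref{l.basic}(i) for the two ends of the chain, and Lemma~\ref{l.basic}(iii) for the other intervals. We obtain
$$\Big|\sum_{n(I)=n}F_I^\xi(x)\Big|\le C\sigma_n+\Big|\sum_{I'\subsetneq I\subsetneq I''}F_I^\eta(x)\Big|\le C\sigma_n+H_\tau(x).$$
By our supposition, $H_\tau(x)\le2^{-n/2}\lambda/8$. Summing over $n$ gives $R_{a,b}f(x)\le C'\sigma_0+\lambda/2$. For small $c$ this is at most $\lambda$, a contradiction.
\end{proof}

If the intervals $[a_j,b_j)$ are disjoint, a given $\eta$ lies in at most two of their closures. Hence
$$\cN_\lambda\le2\sum_\tau1_{U_\tau}\quad\text{on }E_\delta .$$
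By Lemma~\ref{l.tree} with exponent $s+5$, and by \eqref{e.count},
$$\sum_{\tau\in\bT_{n+1}}|U_\tau|\lesssim\Big(\frac{2^{n/2}\sigma_n}\lambda\Big)^{s+5}\frac{\|f\|_2^2}{\sigma_n^2}\le2^{-n/2}\Big(\frac{\sigma_0}\lambda\Big)^{s+3}\frac{\|f\|_2^2}{\lambda^2}.$$
Since $\sigma_0/\lambda\lesssim\min(1,\delta/\lambda)$, the sum over $n\ge0$ is acceptable. Finally, $\bT_0$ is empty unless $\sigma_0=c\lambda<C_0\delta$. In that case $\min(1,\delta/\lambda)\gtrsim1$, and \eqref{e.count} gives $\sum_{\tau\in\bT_0}|U_\tau|\lesssim\lambda^{-2}\|f\|_2^2$. This proves Proposition~\ref{p.lebesgue}.\qed

\section{The weighted jump inequality}\label{s.weights}

For a convex function $\Psi:[0,\infty)\to[0,\infty)$ with $\Psi(0)=0$, put
$$V_\Psi f=\sup\sum_j\Psi(|S_{a_j,b_j}f|),$$
the supremum again being over finite families of disjoint intervals.

\begin{lemma}\label{l.offsupport}
There is an absolute constant $C_1$ with the following property. If $J$ is dyadic and $f\in L^1$ vanishes on $J^*$, then
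$$V_\Psi(f/C_1)(x)\le V_\Psi f(y),\qquad x,y\in J .$$
\end{lemma}

\begin{proof}
Let $\ell=1/|J|$, and call the intervals $[i\ell,(i+1)\ell)$, $i\in\ZZ$, \emph{blocks}.

\emph{Walsh case.} By \eqref{e.walshproj}, the sum over a full block vanishes at $x$. On each block the sign $W_n(x)W_n(y)$ is constant. So $|S_{a,b}f(x)|$ is at most the sum of two terms $|S_{a',b'}f(y)|$, taken over disjoint subintervals of $[a,b)$. By convexity, any $C_1\ge2$ works.

\emph{Trigonometric case.} If $b-a\le\ell$, write $e_n(x)=e_n(y)e_n(x-y)$ and sum by parts. This gives
$$|S_{a,b}f(x)|\le8\max_{a<b'\le b}|S_{a,b'}f(y)| .$$
So any family of disjoint intervals of length at most $\ell$ satisfies
\begin{equation}\label{e.short}
\sum_j\Psi(|S_{a_j,b_j}f(x)|/8)\le V_\Psi f(y).
\end{equation}
Let $\beta_i$ be the maximum of $|S_{a,b}f(x)|$ over subintervals of the $i$th block. Then \eqref{e.short} gives $\sum_i\Psi(\beta_i/8)\le V_\Psi f(y)$.

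To treat longer intervals, we may assume that $|J|\le1/4$, since otherwise $f=0$. Choose a smooth $\varphi$ supported in $(-|J|,|J|)$, with $\varphi(0)=1$ and $|\widehat\varphi(v)|\lesssim\ell^{-1}(1+|v|/\ell)^{-4}$. Since $f$ vanishes on $3J$,
$$\sum_{v\in\ZZ}\widehat\varphi(v)S_{a+v,b+v}f(x)=\int f(x-z)\varphi(z)\sum_{a\le n<b}e_n(z)\,dz=0 .$$
Therefore
$$S_{a,b}f(x)=\sum_v\widehat\varphi(v)\big(S_{a,b}f(x)-S_{a+v,b+v}f(x)\big).$$
Up to signs, the difference in parentheses consists of the sum over the frequencies between $a$ and $a+v$, and the sum over those between $b$ and $b+v$. Splitting these along blocks gives
$$|S_{a,b}f(x)|\le\sum_ic_i(a,b)\beta_i,$$
where
$$c_i(a,b)=C(1+|i-a/\ell|)^{-3}+C(1+|i-b/\ell|)^{-3}.$$
If the intervals $[a_j,b_j)$ are disjoint and longer than $\ell$, then the $a_j$ are $\ell$-separated, and so are the $b_j$. Thus the row and column sums of the matrix $c_i(a_j,b_j)$ are bounded by an absolute constant $C_2\ge1$. By convexity,
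$$\sum_j\Psi\Big(\frac{|S_{a_j,b_j}f(x)|}{8C_2}\Big)\le\sum_{i,j}\frac{c_i(a_j,b_j)}{C_2}\Psi(\beta_i/8)\le V_\Psi f(y).$$
Together with \eqref{e.short}, this proves the lemma with $C_1=16C_2$.
\end{proof}

We use the truncated variation $Y_\lambda=V_\Psi$, with $\Psi(v)=(v-\lambda)_+$, as a convex substitute for $\lambda N_\lambda$. This functional is studied in \cite{Lo}; compare the interpolation approach to jumps in \cite{PX,MSZ}. It satisfies
\begin{equation}\label{e.Y}
\lambda N_{2\lambda}f\le Y_\lambda f\le\sum_{j\ge0}2^{j+1}\lambda N_{2^j\lambda}f,\qquad Y_{\sum\lambda_m}\Big(\sum f_m\Big)\le\sum Y_{\lambda_m}f_m .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We may assume that $w$ is not zero and that the right side of \eqref{e.main} is finite. Then $f\in L^2$. Write $D(\lambda)=\lambda^{-1}\min(1,\delta/\lambda)^s$. Proposition~\ref{p.lebesgue} and \eqref{e.Y} give, for every $h\in L^2$,
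\begin{equation}\label{e.Ybound}
\int_{\{Mh\le\delta\}}Y_\lambda h\lesssim D(\lambda)\|h\|_2^2 .
\end{equation}
Let $G\subset\{Mf\le\delta\}$ have positive measure. For $m\ge0$, let $f_m$ be the restriction of $f$ to $\{2^{-m-1}<M1_G\le2^{-m}\}$. We claim that, for all $\lambda>0$,
\begin{equation}\label{e.gain}
\int_GY_\lambda f_m\lesssim2^{-m}D(\lambda)\|f_m\|_2^2 .
\end{equation}

For $m\le2$ this follows from \eqref{e.Ybound}. For $m\ge3$, cover almost all of $G$ by the maximal dyadic intervals $J$ with $|G\cap J|>4\cdot2^{-m}|J|$. Then $M1_G>2^{-m}$ on $J^*$, so $f_m$ vanishes on $J^*$. If $J=\TT$, then $f_m=0$. Otherwise $|G\cap J|\le8\cdot2^{-m}|J|$, by maximality. Since $J$ meets $G$ and $f_m$ vanishes on $J^*$, we also have $Mf_m\le C\delta$ throughout $J$. By Lemma~\ref{l.offsupport},
$$\int_GY_\lambda f_m\le C_1\sum_J|G\cap J|\inf_JY_{\lambda/C_1}f_m\lesssim2^{-m}\int_{\{Mf_m\le C\delta\}}Y_{\lambda/C_1}f_m .$$
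Now \eqref{e.gain} follows from \eqref{e.Ybound}, with $C\delta$ in place of $\delta$.

Choose $\epsilon>0$ so small that $\beta=1-\epsilon(s+1)$ exceeds $1/t$. Put $\lambda_m=(1-2^{-\epsilon})2^{-\epsilon m}\lambda$. Then $\sum\lambda_m=\lambda$ and $D(\lambda_m)\lesssim2^{\epsilon(s+1)m}D(\lambda)$. So \eqref{e.Y} and \eqref{e.gain} give
$$\int_GY_\lambda f\lesssim D(\lambda)\int|f|^2(M1_G)^\beta .$$
Apply this to $G=\{Mf\le\delta,\ w>v\}$, for which $M1_G\le\min(1,M_tw/v)^t$, and integrate over $v>0$. Since $t\beta>1$,
$$\int_{\{Mf\le\delta\}}Y_\lambda f\;w\lesssim D(\lambda)\int|f|^2M_tw .$$
The first inequality in \eqref{e.Y} now gives \eqref{e.main}.
\end{proof}

\section{Proofs of the positive results}\label{s.theorems}

\begin{proposition}\label{p.critical}
Let $t>1$ and let $w\ge0$ be integrable. For all $\lambda>0$,
\begin{align}
\lambda^{r'}w(\{V^rf>\lambda\})&\le C_{r,t}\int|f|^{r'}M_tw,&&2<r<\infty,\label{e.weak}\\
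\lambda^{r'}\int(N_\lambda f)^{r'/r}w&\le C_{r,t}\int|f|^{r'}M_tw,&&2\le r<\infty.\label{e.strongjump}
\end{align}
\end{proposition}

\begin{proof}
The case $r=2$ of \eqref{e.strongjump} is contained in Theorem~\ref{t.main}. Let $r>2$, and write $\rho=r'\in(1,2)$. For $s>2$ we have $(V^sh)^s\le\sum_{j\in\ZZ}2^{(j+1)s}N_{2^j}h$. So Theorem~\ref{t.main} gives
\begin{equation}\label{e.localvar}
\int_{\{Mh\le\delta\}}(V^sh)^sw\lesssim\delta^{s-2}\int|h|^2M_tw .
\end{equation}

In \eqref{e.weak} we may take $\lambda=1$. Let $\Omega=\{M(|f|^\rho)>1\}$. The Fefferman--Stein inequality gives $w(\Omega)\lesssim\int|f|^\rho Mw$, and $Mw\le M_tw$. Put $f_0=f1_{\{|f|\le1\}}$, and $f_m=f1_{\{2^{m-1}<|f|\le2^m\}}$ for $m\ge1$. Outside $\Omega$,
$$Mf_m\le\delta_m:=2^{(1-m)(\rho-1)},\qquad m\ge0 .$$
Fix $2<s_0<r<s_1<\infty$. For any numbers $v_m\ge0$,
\begin{equation}\label{e.numeric}
\Big(\sum_mv_m\Big)^r\lesssim\Sigma:=\sum_m\sum_{i=0,1}\delta_m^{r-s_i}v_m^{s_i}.
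\end{equation}
Indeed, $v_m\le\Sigma^{1/r}\min_i(\delta_m/\Sigma^{1/r})^{1-r/s_i}$. The two exponents have opposite signs and $(\delta_m)$ is geometric, so these bounds sum to $O(\Sigma^{1/r})$.

Apply \eqref{e.numeric} with $v_m=|S_{a_j,b_j}f_m(x)|$, and sum over $j$. Then \eqref{e.localvar} gives
$$\int_{\TT\setminus\Omega}(V^rf)^rw\lesssim\sum_{m,i}\delta_m^{r-s_i}\int_{\TT\setminus\Omega}(V^{s_i}f_m)^{s_i}w\lesssim\sum_m\delta_m^{r-2}\int|f_m|^2M_tw .$$
Since $(\rho-1)(r-2)=2-\rho$, we have $\delta_m^{r-2}|f_m|^2\lesssim|f_m|^\rho$. Chebyshev's inequality now proves \eqref{e.weak}.

In \eqref{e.strongjump} we may take $\lambda=2$. Note that $r'/r=\rho-1$. Fix $1<\rho_0<\rho<\rho_1<2$. If $N_1h>v$, then $V^{\rho_i'}h>v^{1/\rho_i'}$. So \eqref{e.weak} gives
$$w(\{N_1h>v\})\lesssim v^{1-\rho_i}\int|h|^{\rho_i}M_tw .$$
Since $N_2f\le N_1(f1_{\{|f|>v\}})+N_1(f1_{\{|f|\le v\}})$, it follows that
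$$w(\{N_2f>2v\})\lesssim v^{1-\rho_0}\int_{\{|f|>v\}}|f|^{\rho_0}M_tw+v^{1-\rho_1}\int_{\{|f|\le v\}}|f|^{\rho_1}M_tw .$$
Multiplying by $v^{\rho-2}$ and integrating over $v>0$ proves \eqref{e.strongjump}.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{t.jump}, and of Theorem~\ref{t.var}(a),(b)]
The classes $A_q$ increase with $q$, so we may assume that $w\in A_\nu$ with $\nu=p/r'\ge1$. If $\nu=1$, choose $t>1$ with $M_tw\le Cw$ and apply Proposition~\ref{p.critical}.

If $\nu>1$, then $w_*=w^{1-\nu'}$ lies in $A_{\nu'}$, and hence in $A_{\nu'/t}$ for some $t>1$. By Muckenhoupt's theorem, $M_t$ is bounded on $L^{\nu'}(w_*)$. So H\"older's inequality gives, for $h\ge0$,
$$\int|f|^{r'}M_th\le C_w\|f\|_{L^p(w)}^{r'}\|h\|_{L^{\nu'}(w_*)} .$$
Applying \eqref{e.strongjump} with the weight $h$, and using duality, we obtain \eqref{e.jump}.

Next take $h=w1_{\{V^rf>\lambda\}}$ in \eqref{e.weak}. Its norm in $L^{\nu'}(w_*)$ is $w(\{V^rf>\lambda\})^{1/\nu'}$, so $V^r$ maps $L^p(w)$ to $L^{p,\infty}(w)$. Since $w\in A_{\tilde p/r'}$ for all $\tilde p$ close to $p$, Marcinkiewicz interpolation gives (b).
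\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.var}(c)]
We follow the scheme of \cite{Ler,LO}. For dyadic $I$, let $m_I$ be the $L^{r'}$ average of $|f|$ over $I^*$. By part (a) and the maximal theorem, there is $A=A(r)$ such that, for every $I$, the set
$$Z_I=\{x\in I:V^r(f1_{I^*})(x)+M_{r'}(|f|1_{I^*})(x)>Am_I\}$$
has measure at most $|I|/8$.

Let $J$ run over the maximal dyadic subintervals of $I$ with $|Z_I\cap J|>|J|/4$. They cover $Z_I$ up to a null set, their total length is at most $|I|/2$, and $|Z_I\cap J|\le|J|/2$. So each $J$ contains a point $y\notin Z_I\cup Z_J$. Since $J^*\subset I^*$, this implies $m_J\le Am_I$ and
$$V^r(f1_{I^*\setminus J^*})(y)\le Am_I+Am_J\lesssim m_I .$$
Lemma~\ref{l.offsupport}, with $\Psi(v)=v^r$, extends this bound to all of $J$. Thus almost everywhere
$$1_IV^r(f1_{I^*})\le Cm_I1_I+\sum_J1_JV^r(f1_{J^*}).$$
Iterate, starting from $I=\TT$. After $n$ steps the remainder is supported on a set of measure at most $2^{-n}$. The sets $I\setminus\bigcup J$ are the required disjoint subsets.
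\end{proof}

\begin{remark}\label{r.line}
Let $f\in C_c^\infty(\RR)$, and for large $L$ regard $f_L(x)=f(Lx)$, $|x|\le1/2$, as a function on $\TT$. The Riemann sums $S_{\lfloor aL\rfloor,\lfloor bL\rfloor}f_L(x/L)$ converge to $\int_a^b\widehat f(\xi)e^{2\pi ix\xi}\,d\xi$. By Fatou's lemma and density, the unweighted forms of \eqref{e.jump} and Theorem~\ref{t.var}(a) therefore hold for Fourier integrals. This is the setting of the question in \cite{DDU}.
\end{remark}

\section{Sharpness}\label{s.sharp}

\subsection{The range of exponents}
We first prove necessity in Theorem~\ref{t.jump}, using standard examples. By Khintchine's inequality, there is $f$ with $\|f\|_p\lesssim1$ that has $2^k$ coefficients of modulus $2^{-k/2}$. Then $N_\lambda f\ge2^k$ everywhere for $\lambda=2^{-k/2-1}$. So \eqref{e.jump} with $w\equiv1$ forces $r\ge2$.

Next let $f=1_{[0,2^{-k})}$ and $\lambda=2^{-k-1}$. In both systems $|\widehat f(n)|>\lambda$ for $0\le n<2^{k-1}$. Hence $\lambda(N_\lambda f)^{1/r}\gtrsim2^{-k/r'}$ everywhere. The weight $w=d(\cdot,0)^\beta$ lies in $A_q$ if $\beta=0$ or $0<\beta<q-1$, and $\|f\|_{L^p(w)}\lesssim2^{-k(1+\beta)/p}$. So \eqref{e.jump} forces $p\ge(1+\beta)r'$ for all these $\beta$, that is, $p\ge qr'$. The same example shows that $V^r$ cannot map $L^p(w)$ to $L^{p,\infty}(w)$ for all $w\in A_q$ if $p<qr'$.

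In Theorem~\ref{t.var}(a), weak type cannot be improved to strong type. For trigonometric series this is shown in \cite[Section 2]{OSTTW}. For Walsh series take the same $f$, and let $j\le k$. By \eqref{e.walshproj}, there are $2^{k-j}$ disjoint intervals whose sums have modulus $2^{j-k}$ on $[0,2^{-j})$. So $(V^rf)^{r'}\ge2^{j-k}$ there, and $\|V^rf\|_{r'}^{r'}\gtrsim k\|f\|_{r'}^{r'}$.

\subsection{Proof of Theorem~\ref{t.counter}}
All functions are extended periodically. Put
$$\cJ f=\sup_{\lambda>0}\lambda(N_\lambda f)^{1/2},\qquad\fl(u)=\sup_{v>0}v\big(\#\{n:|\widehat u(n)|>v\}\big)^{1/2}.$$
Note that $\cJ f\ge\sup_{a,b}|S_{a,b}f|$. If $|u|=1$, then $\fl(u)\le1$, and $\fl(u)$ measures the flatness of the spectrum of $u$. Fix $A>0$.

\begin{lemma}\label{l.flat}
There is $\epsilon>0$ such that, for every $\vartheta<1$, some $u$ with $|u|=1$ and $\fl(u)>\vartheta$ satisfies $\sup_{a,b}|S_{a,b}u|>A$ on a set of measure at least $\epsilon$.
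\end{lemma}

\begin{proof}
The Lebesgue constants are unbounded. So there are $m$ and $g$, with $|g|=1$, such that $|S_{0,m}g|>A+1$ on a set of measure $\epsilon_0>0$. We may take $g$ to be a dyadic step function in the Walsh case, and smooth in the trigonometric case.

\emph{Walsh case.} Suppose that $g$ is constant on the dyadic intervals of length $2^{-k}$. We use a bent function of Maiorana--McFarland type \cite{Mc}:
$$u(x)=(W_jg)(2^kx),\qquad j2^{-k}\le x<(j+1)2^{-k},\quad0\le j<2^k .$$
For $0\le\xi,\zeta<2^k$, the symmetry $W_\zeta(j2^{-k})=W_j(\zeta2^{-k})$ gives
$$\widehat u(2^k\xi+\zeta)=2^{-k}\int gW_\xi\sum_jW_j(\zeta2^{-k})W_j=2^{-k}(gW_\xi)(\zeta2^{-k}).$$
So $\fl(u)=1$. By \eqref{e.walshproj}, $S_{0,2^km}u(x)=(S_{0,m}g)(2^kx)$ on $[0,2^{-k})$. Take $\epsilon=2^{-k}\epsilon_0$.

\emph{Trigonometric case.} For large integers $L$ and $j$, put $Q=2jL$ and $B=QL$. Define
$$c(x)=e^{\pi iBx^2}\quad(0\le x<1),\qquad u(x)=c(x)g(Qx).$$
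For $0\le y<z\le1$, the $n$th coefficient of $c1_{[y,z)}$ has modulus
$$B^{-1/2}\Big|\int_{\sqrt B(y-n/B)}^{\sqrt B(z-n/B)}e^{\pi iv^2}\,dv\Big| .$$
The full Fresnel integral has modulus one. With Parseval's identity, this gives
\begin{equation}\label{e.chirp}
\big\|\,|\widehat{c1_{[y,z)}}|-B^{-1/2}1_{[yB,zB)}\big\|_{\ell^2}\to0\qquad(B\to\infty).
\end{equation}

If $x$ and $x+k/L$ lie in $[0,1)$, then $c(x)e_{Qk}(x)=c(x+k/L)$. Since $\widehat g\in\ell^1$, the $L^2$ distance from $u$ to $\sum_k\widehat g(k)c(\cdot+k/L)$ tends to zero as $L\to\infty$, uniformly in $j$. The latter function has coefficients $\widehat c(n)g(n/L)$, of modulus $|\widehat c(n)|$. By \eqref{e.chirp}, we can therefore fix $L$ so that $\fl(u)>\vartheta$ for all large $j$.

Let $I_l=[l/L,(l+1)/L)$ for $0\le l<L$, and let $j\to\infty$. By \eqref{e.chirp}, the function $e_{Qk}c1_{I_l}$ is within $o(1)$ in $L^2$ of a polynomial with spectrum in $[(l+k)Q,(l+k+1)Q)$. Hence
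$$S_{lQ,(l+m)Q}u(x)=c(x)(S_{0,m}g)(Qx)+o(1)\quad\text{in }L^2(I_l).$$
For large $j$, the lemma follows with $\epsilon=\epsilon_0/2$.
\end{proof}

Let $\rho$ be the supremum of $|\{\cJ f>A\}|$ over all $f$ with $|f|=1$. We show that $\rho=1$. Take such an $f$, a number $\vartheta\in(0,1)$, and the function $u$ of Lemma~\ref{l.flat}. Put
$$E=\{\vartheta\cJ f>A\},\qquad E'=\Big\{\sup_{a,b}|S_{a,b}u|>A\Big\},\qquad f_Q(x)=f(x)u(Qx),$$
and let $Q\to\infty$ through powers of two. We use Fej\'er's lemma: for bounded $h_1$ and $h_2$, the integral $\int h_1(x)h_2(Qx)\,dx$ tends to $\int h_1\int h_2$.

For fixed $\xi$ and $n$, it gives $\widehat{f_Q}(Q\xi+n)\to\widehat u(\xi)\widehat f(n)$. Therefore
$$|S_{Q\xi+a,Q\xi+b}f_Q(x)|\to|\widehat u(\xi)|\,|S_{a,b}f(x)| .$$
For large $Q$, the translates by $Q\xi$ of a fixed finite family of disjoint intervals are disjoint. So $\liminf_Q\cJ f_Q\ge\fl(u)\cJ f$ pointwise. Thus $\cJ f_Q>A$ on $E$, except on a set of measure $o(1)$.

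On the other hand, approximating $f$ by a polynomial in $L^2$ shows that, for fixed $a<b$,
$$S_{Qa-Q',Qb-Q'}f_Q(x)-f(x)(S_{a,b}u)(Qx)\to0\quad\text{in }L^2 .$$
Here $Q'=0$ in the Walsh case and $Q'=Q/2$ in the trigonometric case. Thus $\cJ f_Q>A$ on $\{x:Qx\in E'\}$, again except on a set of measure $o(1)$.

By Fej\'er's lemma, the measure of $E\cup\{x:Qx\in E'\}$ tends to $|E|+(1-|E|)|E'|$. Hence $\rho\ge|E|+(1-|E|)\epsilon$. Letting $\vartheta\to1$ and taking the supremum over $f$, we get $\rho\ge\rho+(1-\rho)\epsilon$. So $\rho=1$, and Theorem~\ref{t.counter} is proved.\qed

Since $V^2f\ge\cJ f$, this also shows that the condition $r>2$ in Theorem~\ref{t.var} is necessary in both systems.

\end{document}
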